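\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[top=1in,bottom=1in,a4paper]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\HH}{\mathbb H}
\newcommand{\bG}{\mathbf G}\newcommand{\MT}{\mathbf{MT}}
\newcommand{\cB}{\mathcal B}\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\fX}{\mathfrak X}
\newcommand{\mot}{\mathrm{mot}}\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\divi}{div}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
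\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem*{MainConj}{Conjecture}
\numberwithin{equation}{section}

\title[The motivic Mumford--Tate conjecture for HK varieties]{Abelian Motives and the Motivic Mumford--Tate Conjecture for Hyper-K\"ahler Varieties with $b_2\geq7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every projective hyper-K\"ahler variety with $b_2\geq7$ has an abelian Andr\'e motive. Its Hodge classes are therefore absolute Hodge, and its Mumford--Tate group, connected $\ell$-adic monodromy group and motivic Galois group coincide. The proof produces, in each deformation class, a degeneration whose limit motive has only Tate composition factors. We localize the limit motive over the base of a Lagrangian fibration. The local pieces are then generated by algebraic cycles that come from nearby fibrations, which we control by reduction modulo $p$.
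\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a smooth projective variety over a finitely generated subfield $K\subset\CC$. Three algebraic groups act on its cohomology: the Mumford--Tate group $\MT(X_\CC)$, the $\ell$-adic monodromy group $\bG_\ell(X)$, and Andr\'e's motivic Galois group $\bG_{\mot}(X_\CC)$ \cite{And96b}.

\begin{MainConj}[motivic Mumford--Tate conjecture]
For every prime $\ell$, the comparison isomorphism gives
\[
\bG_\ell(X)^\circ=\MT(X_\CC)_{\QQ_\ell}=\bG_{\mot}(X_\CC)_{\QQ_\ell}.
\]
\end{MainConj}

The first equality is the usual Mumford--Tate conjecture. The second says that all Hodge classes on powers of $X_\CC$ are motivated. We prove the conjecture for hyper-K\"ahler varieties with $b_2\geq7$, in every dimension and for every deformation type.

\subsection{Earlier work and the remaining difficulty}
Let $X$ be hyper-K\"ahler. For $b_2\geq4$, Andr\'e proved both equalities in degree two \cite{And96a}. For the four known deformation types, Soldatenkov \cite{Sol22} and Floccari--Fu--Zhang \cite{FFZ21} proved them in all degrees, using explicit members of each deformation class. For arbitrary $X$, Tang--Zou \cite{TZ26} proved the first equality after semisimplification. Ito--Zou \cite{IZ26} then proved semisimplicity, and with it the usual conjecture.

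These last two results compare realizations with each other. They leave open whether the \emph{defect group} $\ker(\bG_{\mot}(X_\CC)\to\mathrm{GL}(H^2))$ of \cite{FFZ21} contains anything besides the parity operator. One has to show that the classes which stay of Hodge type under all deformations are motivated, with no explicit variety at hand.

\subsection{Main results}
An Andr\'e motive is \emph{abelian} if it lies in the Tannakian category generated by abelian varieties. We consider the condition
\begin{equation}\label{eq:plane}
H^2(X,\QQ)\text{ contains a plane that is isotropic for the Beauville--Bogomolov--Fujiki form.}
\end{equation}
The form has signature $(3,b_2-3)$. By Meyer's theorem, applied twice, \eqref{eq:plane} holds whenever $b_2\geq7$.

\begin{mainthm}\label{A}
Let $X$ be a complex projective hyper-K\"ahler variety satisfying \eqref{eq:plane}, for example one with $b_2(X)\geq7$. Then the Andr\'e motive of $X$ is abelian.
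\end{mainthm}

\begin{mainthm}\label{B}
Let $X$ be a hyper-K\"ahler variety over a finitely generated subfield of $\CC$, such that $X_\CC$ satisfies \eqref{eq:plane}. Then the motivic Mumford--Tate conjecture holds for the total cohomology of $X$.
\end{mainthm}

Our proof uses \eqref{eq:plane} in an essential way. We do not settle the case $b_2\leq4$, nor the cases $b_2=5,6$ without a rational isotropic plane. No such variety is known.

\subsection{Applications}
On any product of these varieties and abelian varieties, all Hodge classes are motivated, hence absolute Hodge (Corollary~\ref{cor:AH}). Grothendieck's period conjecture holds for those of maximal Picard number (Corollary~\ref{cor:periods}).

\subsection{Strategy of proof}
It is enough to find one degeneration whose limit motive has only Tate composition factors. The SYZ conjecture, proved by Engel--Mauri \cite{EM26} and in \cite{OAI26}, provides a Lagrangian fibration $f\colon X\to B$ in the deformation class. There are then three steps.

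\subsubsection{Localizing a limit motive over $B$}
Polarized varieties $X_j$ of bounded degree can converge to $X$ as complex manifolds while they degenerate as projective varieties; compare Verbitsky's ergodicity theorem \cite{Ver15}. We show that the $C^\infty$ maps $f\colon X_j\to B$ are approximated by algebraic data of bounded complexity. The motivic Galois group then acts on $Rf_*\QQ$. This may be seen as a local and motivic form of the $P=W$ identity of \cite{HLSY21}.

\subsubsection{Reducing to algebraic cycles}
By a freeness argument going back to Ng\^o \cite{Ngo10}, the action is determined by its effect on the classes of local branches of $f^{-1}(Z)$, where $Z$ runs over the supports of $Rf_*\QQ$. We must represent these classes by branches of subvarieties of $X_j$ of bounded degree.

\subsubsection{Producing the cycles}
We let $(X,f)$ degenerate, and deform the degeneration with a multiplicative parameter $w$. When $w$ is a $p$-th root of unity, there is a new fibration $f_p$. It reduces to $f$ modulo $p$, as a Halphen pencil of index $p$ does. This identifies the cycle classes attached to $f_p$ and to $f$. A Galois conjugation moves the $p$-adically close parameter to one that is close in the complex topology, and the singular fibers of $f_p$ give the required subvarieties.

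\subsection*{Outline}
Section~\ref{s:prelim} treats limit motives and supports. Section~\ref{s:approx} carries out the first two steps, ending with the criterion of Theorem~\ref{thm:criterion}. Sections~\ref{s:family} and~\ref{s:torsion} verify the criterion. Section~\ref{s:appl} proves Theorem~\ref{B} and the applications.

\subsection*{Notation}
We write $\dim X=2n$, $\sigma$ for the symplectic form, and $(\ ,\ )$ for the Beauville--Bogomolov--Fujiki form. Cohomology has rational coefficients unless stated otherwise. The oscillation of a real function is $\osc G=\sup G-\inf G$. In estimates, $C$ is a constant that may change from line to line.

\section{Limit motives and Lagrangian fibrations}\label{s:prelim}

\subsection{Limit motives}
Let $\bG$ be the Tannaka group of Nori motives over $\CC$, and let $\chi$ be its character on $\QQ(-1)$. Pure Nori motives are the same as Andr\'e motives \cite[\S10.2]{HMS17}. We say that a Nori motive is \emph{of Tate type} if its composition factors have the form $\QQ(i)$.

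Let $\cW$ be a semistable projective degeneration over an algebraic curve, with special fiber $\cW_0$ and nearby cycle complex $\Psi$. We use Ayoub's motivic nearby cycles \cite{Ayo07,Ayo10} and the Nori realization \cite{Tub}. They lift the diagram $T\mapsto R\Gamma(T,\Psi)$, indexed by the closed subvarieties of $\cW_0$, to the derived $\infty$-category of Nori motives. Cup products, Gysin maps and specialization maps are motivic. The \emph{limit motive} is $H^*(\cW_0,\Psi)$.

We have $\cH^0\Psi=\QQ$, and the stalks of $\cH^1\Psi$ are sums of copies of $\QQ(-1)$. Hence $\bG$ acts trivially on $H^0(T,\Psi)$, and
\begin{equation}\label{eq:H1}
H^1(T,\Psi)\text{ has weights in }[0,2],\text{ with }\mathrm{gr}^W_0\text{ and }\mathrm{gr}^W_2\text{ of Tate type.}
\end{equation}

\begin{prop}\label{prop:limit}
If a degeneration $\cW$ of hyper-K\"ahler varieties has a limit motive of Tate type, then its very general fiber has an abelian motive.
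\end{prop}
\begin{proof}
After a finite base change, let $A$ be the Kuga--Satake abelian scheme of the smooth part of $\cW$. The degeneration has type~III, so $A$ has totally degenerate reduction. By \eqref{eq:H1}, the limit motive of $A$ is of Tate type. The same then holds for the fiber products $\cW\times A^m$.

Let $t$ be very general. A Hodge class on $\cW_t\times A_t^m$ becomes monodromy invariant after a finite base change. It then comes from a smooth compactification $\overline V$ of the total space. The maps from $H^*(\overline V)$ to the cohomology of the fiber and to the limit motive are motivic and have the same kernel. Their common image is a sum of pure motives of Tate type, so the class is motivated.

Finally, the Hodge structure $H^*(\cW_t)$ lies in the tensor category generated by $H^1(A_t)$ \cite{KSV19}. It is thus a direct summand of a sum of twists of the $H^*(A_t^m)$. We have just shown that the inclusion and the projection are motivated.
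\end{proof}

\subsection{Supports}\label{ss:supports}
A \emph{fibration} will mean a Lagrangian fibration $f\colon X\to B$ of a projective hyper-K\"ahler variety, with connected fibers and normal base. Its \emph{class} $\lambda$ is the pullback of an ample class. We use the following facts.
\begin{itemize}
\item The map $f$ is equidimensional, $b_2(B)=1$, and $R^1f_*\cO_X$ is torsion free. A smooth fiber is an abelian variety, and restriction to it has kernel $\lambda^\perp$ on $H^2(X)$. See \cite{HM22}.
\item The fibration deforms along with $\lambda$ \cite{Mat16}.
\item Every nonzero nef isotropic line bundle on a compact hyper-K\"ahler manifold is semiample \cite[Theorem~1.2]{EM26}.
\end{itemize}

Put $\cP_i={}^p\cH^{n+i}(Rf_*\QQ)$. A \emph{support} of $f$ is the support of a simple summand of some $\cP_i$. The \emph{length} of $f$ is the length of $\bigoplus_i\cP_i\otimes\CC$.

Let $Z$ be a support. We always write $k=\dim Z$ and $r=n-k$. Fix a stratification of $f$, and let $Z^\circ$ be the open stratum of $Z$. For $b\in Z^\circ$, let $N_b\subset H^*(X_b)$ consist of the classes that are supported on $f^{-1}(Z)$ near $X_b$. It lies in degrees $2r,\dots,2n$. Its lowest piece $L_b=N_b^{2r}$ is spanned by the classes of the local branches of $f^{-1}(Z)$.

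By the decomposition theorem, $N_b^m$ is the stalk of the part of $\cP_{m-r}$ with strict support $Z$. The quotient $H^m(X_b)/N_b^m$ comes from summands of the $\cP_i$ with $i>m-r$ and with larger support.

Part~(2) of the next lemma is a form of Ng\^o's freeness theorem; see \cite{dCKS26} for fibrations over a smooth base. We include a proof of the version we need.

\begin{lemma}\label{lem:free}
\begin{enumerate}[(1)]
\item A local section of $R^1f_*\QQ$ that vanishes on the smooth fibers is zero.
\item The space $N_b$ is generated by $L_b$ under cup product with $H^1(X_b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The exponential sequence embeds $R^1f_*\ZZ$ in the torsion-free sheaf $R^1f_*\cO_X$. This gives (1).

For (2), let $O$ be a small neighborhood of $b$ and $\omega$ an integral K\"ahler form. For $\theta\in H^1(f^{-1}O,\ZZ)$, the current $f_*(\sigma\wedge\theta\wedge\omega^{n-1})$ on $O_{\mathrm{reg}}$ is closed of type $(1,0)$, hence holomorphic. Its pullback extends to $f^{-1}O$ by equidimensionality. The $\sigma$-dual vector field is vertical. On a smooth fiber, its flow is the periodic translation along the cycle dual to $\theta\omega^{n-1}$. It therefore generates a circle action over $O$.

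These actions commute. They give anticommuting derivations $\iota_\theta$ of degree $-1$ on $H^*(X_b)$ that preserve $N_b$ and satisfy
\[
\iota_\theta\theta'=\pm\int_{[X_b]}\theta\,\theta'\omega^{n-1}.
\]
Here $[X_b]$ is the limit of the cycles of smooth fibers. By the Hodge--Riemann relations on its components, this skew form has rank $\dim\mathrm{gr}^W_1H^1(X_b)$.

We claim that the rank is at least $2k$. Take $k$ functions on $O$ that are coordinates on $Z$. Their Hamiltonian fields commute and are independent at every point of $X_b$. Let $H$ be the Zariski closure of their flows in the automorphism group of the reduced fiber. It is connected and commutative, so a closed orbit $A$ is an abelian variety, of dimension at least $k$. The contractions of $\omega$ with $H_1(H)$ lie in $H^1(X_b)$, and their restrictions span $H^1(A)$. This proves the claim.

Choose a nondegenerate subspace $\Theta\subset H^1(X_b)$ of dimension $2k$. The Clifford relations give $N_b=\bigwedge^*\Theta\otimes N'$ for a graded subspace $N'$. The degrees of $N_b$ lie between $2r$ and $2r+2k$, so $N'=L_b$.
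\end{proof}

\subsection{Cycles and specialization}\label{ss:cycles}
Let $\phi\colon Y\to B$ be a projective morphism from a smooth space, with a relatively ample class $\kappa$. Let $Z\subset B$ be closed, with $E=\phi^{-1}(Z)$ of codimension at least $r$. The class $\kappa$ determines a canonical splitting of $R\phi_*\QQ$ into shifted perverse sheaves \cite{Del94}. Projection onto the summands supported in $Z$ gives a map
\[
\varpi\colon H^{2r}(Y)\longrightarrow H^{2r}_E(Y).
\]
The target is the group of codimension-$r$ cycles on $E$. We write $\Gamma(\alpha)\in H^{2r}(Y)$ for the class of the cycle $\varpi(\alpha)$. The construction is local on $B$. It works for analytic spaces \cite{Sai88} and with $\ell$-adic coefficients. In the setting of \S\ref{ss:supports}, $\Gamma$ induces the identity on $L_b$.

\begin{lemma}\label{lem:special}
Let $\phi\colon Y\to B$ be a morphism of projective schemes over a discrete valuation ring, with $Y$ smooth. Suppose that the $\QQ_\ell$-local systems in the decomposition theorem for the geometric generic fiber have rank at most $m$. Suppose that the residue characteristic is zero or exceeds $\ell^m$. Then the nearby cycles of each simple summand are supported exactly on the specialization of its support. In particular, the length cannot drop under specialization. If it stays the same, simple summands specialize to simple summands.
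\end{lemma}
\begin{proof}
Nearby cycles are perverse exact and carry $R\phi_{\bar\eta*}\QQ_\ell$ to $R\phi_{\bar s*}\QQ_\ell$. At a generic point of the specialized support, they are computed by taking invariants of the local system under geometric inertia groups. These groups are trivial in residue characteristic zero and pro-$p$ in residue characteristic $p$. They act trivially, since $\mathrm{GL}_m(\ZZ_\ell)$ has no element of prime order $p>\ell^m$.
\end{proof}

\section{Algebraic approximation of a Lagrangian fibration}\label{s:approx}

\begin{definition}
Let $f\colon X\to B$ be a fibration with class $\lambda$. An \emph{approximating sequence} consists of numbers $t_j\to\infty$, fibers $X_j$ of a holomorphic deformation of $X$ at distance $O(1/t_j)$ from $X$, and ample integral classes $h_j$ on $X_j$, such that
\[
(h_j,h_j)\text{ is constant},\qquad (h_j,\lambda)=0,\qquad \|h_j\|=O(t_j).
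\]
Here $\|\cdot\|$ is any norm on $H^2(X,\RR)$. We identify $X_j$ with $X$ by a smooth trivialization, so that $f$ is a $C^\infty$ map on $X_j$.
\end{definition}

By Matsusaka's theorem, the polarized varieties $(X_j,h_j)$ form a bounded family.

\subsection{Oscillation on holomorphic curves}
Let $Y$ be a Hermitian manifold and $\phi\colon Y\to\PP^m$ a holomorphic map. Give $Y$ a second complex structure by moving a distance $O(1/t)$ in a trivialized holomorphic family. Cover a fixed compact subset by finitely many coordinate unit balls for the second structure. We choose them uniformly in $t$, and so that the concentric balls of radius $3$ are also charts.

Let $\Sigma$ be a compact connected Riemann surface, possibly with boundary. Map it to the compact subset by a nonconstant map that is holomorphic for the second structure. Give $\Sigma$ the induced metric and put $\rho=|d\phi|_\Sigma|+1/t$. Since $\bar\partial\phi=O(1/t)$,
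\begin{equation}\label{eq:energy}
\rho^2\,dA\leq C\phi^*\omega_{\mathrm{FS}}+Ct^{-2}\,dA .
\end{equation}

\begin{lemma}\label{lem:osc}
Let $G$ be a function on $\Sigma$ that in each chart has the form $\log|u|+\varphi\circ\phi+\epsilon$. Here $u$ is holomorphic without zeros, $\varphi$ is a fixed smooth function, and $\|\epsilon\|_{C^1}=O(1/t)$. Put $\rho'=\rho+|dG|$. Then
\[
\osc G\leq C\Bigl(\int_\Sigma(\rho'+\rho'^2)\,dA+\int_{\partial\Sigma}\rho'\,ds+\frac1t\Bigr),
\]
where $C$ is independent of $\Sigma$ and $t$.
\end{lemma}
\begin{proof}
Let $\Sigma'$ be a compact connected subsurface inside a chart, and let $\psi$ be holomorphic on it. By the open mapping theorem, every level set of $\operatorname{Re}\psi$ meets $\partial\Sigma'$. A regular level set of $\log|u|$ that misses $\partial\Sigma'$ has flux at least $2\pi$. With the coarea formula, this gives
\begin{equation}\label{eq:piece}
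\begin{aligned}
\osc_{\Sigma'}\operatorname{Re}\psi&\leq\int_{\partial\Sigma'}|d\psi|,\\
\osc_{\Sigma'}\log|u|&\leq\int_{\partial\Sigma'}\bigl|d\log|u|\bigr|+\int_{\Sigma'}\bigl|d\log|u|\bigr|^2.
\end{aligned}
\end{equation}

In each chart, choose a radius in $[2,3]$ such that the integral of $\rho'$ over the preimage of the sphere is at most $C\int_\Sigma\rho'\,dA$. Consider the components $\Sigma'$ of the preimage of the ball that meet the unit ball. Over all charts they cover $\Sigma$, so $\osc G\leq\sum\osc_{\Sigma'}G$. In a chart, $\phi$ is within $O(1/t)$ of a holomorphic map in the $C^1$-norm. Thus \eqref{eq:piece} gives
\[
\osc_{\Sigma'}G\leq C\Bigl(\int_{\partial\Sigma'}\rho'+\int_{\Sigma'}\rho'^2+\frac1t\Bigr).
\]

It remains to count the pieces. If $\Sigma'\neq\Sigma$, then $\Sigma'$ reaches the outer sphere. Apply the first inequality of \eqref{eq:piece} to the coordinates, on the balls of radius between $3/2$ and $2$, and integrate over the radius. It follows that $\operatorname{area}(\Sigma')+\operatorname{length}(\Sigma'\cap\partial\Sigma)$ is bounded below. Since $\rho'\geq1/t$, the terms $1/t$ are absorbed by the integrals.
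\end{proof}

\subsection{Separation by polynomials}
Fix an approximating sequence and put $d=2n$. Choose finite maps $\pi_j\colon X_j\to\PP^d$ given by sections of a fixed multiple of $h_j$. Their degree is constant. Embed $B$ in a projective space, let $\varphi$ be a smooth real function on that space, and fix an index $i$. Let $F_j(y)$ be the $i$-th smallest value of $\varphi\circ f$ on $\pi_j^{-1}(y)$, counted with multiplicity. This is a continuous function on $\PP^d$.

A \emph{positive form} of degree $l$ is a sum $\sum|P|^2$ over a basis of $H^0(\PP^d,\cO(l))$. The proof below combines the polynomial method with a counting argument in the style of Vapnik--Chervonenkis.

\begin{prop}\label{prop:sep}
Let $a<b$. There is a degree $l$ with the following property. For each $R$ and all large $j$, there are positive forms $H,H'$ of degree $l$ such that
\[
H'>RH\text{ on }\{F_j\leq a\},\qquad H>RH'\text{ on }\{F_j\geq b\}.
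\]
\end{prop}
\begin{proof}
\emph{Step 1: variation along curves.} Let $Y_j\subset\PP^d$ be smooth curves of degree $D$ and genus $g$, with marked points $x_{1j},\dots,x_{Nj}$. Suppose that they converge in $\overline M_{g,N}$. Consider the dual graph of the limit, and regard each leg as an edge with a free end. We claim that, after passing to a subsequence, there is a real function on the vertices with value $\lim_jF_j(x_{sj})$ at the $s$-th free end and with total variation at most $CD$. The constant $C$ does not depend on $D$, $g$ or $N$.

The curve $\pi_j^{-1}(Y_j)$ has class a fixed multiple of $Dh_j^{d-1}$. By the Fujiki relation, its area is $O(Dt_j)$ and its $\lambda$-degree is zero. On its normalization, \eqref{eq:energy} for $\phi=f$ gives
\begin{equation}\label{eq:mass}
\int\rho^2\,dA\leq CD/t_j,\qquad\int\rho\,dA\leq CD.
\end{equation}
In particular, the Dirichlet energy of $F_j$ on $Y_j$ tends to zero. Along a subsequence, $F_j$ therefore converges in $W^{1,2}_{\mathrm{loc}}$ to a constant on each component of the limit curve, away from the special points. These constants define the function.

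By Fubini's theorem, we can surround each marked point and each branch of a node by a circle on which $F_j$ converges uniformly, and over whose preimage $\int\rho\,ds\to0$. The circles bound disjoint discs and annuli in $Y_j$, one for each edge. The range of $F_j$ on such a region is an interval contained in the range of $\varphi\circ f$ on its preimage. Apply Lemma~\ref{lem:osc} to the components of these preimages and sum. By \eqref{eq:mass}, the claim follows.

\emph{Step 2: counting patterns.} Fix $a<a'<b'<b$. Say that a sequence of marked curves has \emph{pattern} $\epsilon\in\{0,1\}^N$ if $F_j(x_{sj})\leq a'$ whenever $\epsilon_s=0$, and $F_j(x_{sj})\geq b'$ whenever $\epsilon_s=1$. By Step~1, some level in $(a',b')$ is crossed by at most $C'D$ edges. These edges determine the pattern up to complement. So at most $2(3g+2N)^{C'D}$ patterns occur with a given dual graph.

Take $N=m^d$. A cubical grid shows that $N$ general points impose independent conditions in degree $dm$. By Bertini's theorem, they lie on a smooth complete intersection of $d-1$ hypersurfaces of degree $dm+1$. For this curve $D=O(m^{d-1})$ and $g=O(m^d)$. Fix $m$ so large that
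\begin{equation}\label{eq:count}
2(3g+2N)^{C'D}<2^N.
\end{equation}
Choosing such a curve over the generic point gives a rational map $\Theta\colon(\PP^d)^N\dashrightarrow\overline M_{g,N}$. Embed the target in a projective space so that every closed union of strata is, as a set, a linear section. Write $\Theta=(s_0:s_1:\cdots)$ with forms of multidegree $(l,\dots,l)$. We show that this $l$ works.

\emph{Step 3: duality.} Suppose that the forms $H,H'$ fail to exist for some $R$ and infinitely many $j$. By the Hahn--Banach theorem, there are positive measures $\mu_0$ on $\{F_j\leq a\}$ and $\mu_1$ on $\{F_j\geq b\}$, not both zero, such that
\[
\int(H'-RH)\,d\mu_0+\int(H-RH')\,d\mu_1\leq0\quad\text{for all }H,H'.
\]
Here forms are evaluated on unit vectors. Thus the two Hermitian forms $P\mapsto\int|P|^2d\mu_0$ and $P\mapsto\int|P|^2d\mu_1$ on $H^0(\cO(l))$ are comparable within a factor $R$. Convolve both measures with the same smooth probability measure near the identity of the unitary group. The comparison is preserved. The measures become absolutely continuous, with supports in $\{F_j<a'\}$ and $\{F_j>b'\}$.

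For each pattern $\epsilon$, push $(\sum|s_i|^2)\,\mu_{\epsilon_1}\otimes\dots\otimes\mu_{\epsilon_N}$ forward by $\Theta$ and normalize the mass to one. Let $\mathfrak m_\epsilon$ be a weak limit as $j\to\infty$, taken along a common subsequence. For every linear form $L$, the integrals $\int|L|^2d\mathfrak m_\epsilon$ are comparable within a factor $R^{2N}$. So the supports of all the $\mathfrak m_\epsilon$ have the same linear span. The smallest closed union of strata containing the support is therefore independent of $\epsilon$, and a maximal stratum of this union meets every support. All $2^N$ patterns then occur with a single dual graph, contrary to \eqref{eq:count}.
\end{proof}

\subsection{Passage to a degeneration}

\begin{prop}\label{prop:arc}
Suppose that each $X_j$ carries a fixed number of closed subvarieties of bounded $h_j$-degree. Let $\delta>0$. There are an arbitrarily large index $j$, a semistable projective degeneration $\cW$ of deformations of $X$, a real ray $\gamma$ ending at the singular value, and a homeomorphism $\cW_\gamma\cong X_j\times\gamma$ over $\gamma$, with the following properties.
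\begin{enumerate}[(1)]
\item The given subvarieties correspond to subvarieties of $\cW$.
\item Let $\mathbf f\colon\cW_\gamma\to B$ be the map induced by $f$. Each component of $\cW_0$ has a neighborhood whose image under $\mathbf f$ has diameter less than $\delta$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose finitely many functions $\varphi$ that embed $B$ in a Euclidean space. Apply Proposition~\ref{prop:sep} to each $\varphi$, each index $i$, and each pair of consecutive points of a fine grid. For large $j$ we get a fixed number of pairs $(H,H')$, with margin $R=1/\eta_j$ and $\eta_j\to0$. Put
\[
A=\pi_j^{-1}\{H\leq\eta_jH'\},\qquad A'=\pi_j^{-1}\{H'\leq\eta_jH\}.
\]
Suppose that a connected subset of $X_j$ misses $A$ or $A'$ for every pair. Then the range of $\varphi\circ f$ on it is covered by $\deg\pi_j$ short intervals. If the grid is fine enough, its image in $B$ has diameter less than $\delta$.

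The varieties $X_j$, their subvarieties, the maps $\pi_j$, the bases defining the forms, and the numbers $\eta_j$ vary in one semialgebraic family. By Hardt's triviality theorem \cite[\S9.3]{BCR98}, infinitely many $j$ lie in one piece of the parameter space over which the family and all these subsets are trivial. By curve selection, this piece contains a Nash arc along which $\eta\to0$. The coordinates of the arc are algebraic Puiseux series. They define a complex algebraic curve and a family over it. This gives $\gamma$, the homeomorphism, and (1).

Choose a model on which the fractional ideals generated by the bases are invertible. Locally $H/H'$ is then $|x|^2$ times a positive continuous function, where $x$ is a monomial in local equations of the special fiber. After further blowups and semistable reduction, each of $x^4/\eta$ and $x^4\eta$ is locally regular or has a regular inverse.

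Along a component of $\cW_0$, either $x^4/\eta$ has a pole or $x^4\eta$ has a zero. In the first case $H/H'\geq\eta^{1/2}/C$ near the component, so a neighborhood misses $A$. In the second case a neighborhood misses $A'$. The component has arbitrarily small neighborhoods whose part over $\gamma$ is connected. This proves (2).
\end{proof}

\subsection{A criterion for Tate limits}

\begin{theorem}\label{thm:criterion}
Let $f\colon X\to B$ be a fibration with an approximating sequence. Suppose that for every support $Z$ there are a point $b\in Z^\circ$, a neighborhood $O$ of $b$, and closed subvarieties $E_j\subset X_j$ of codimension at least $r$ and of bounded $h_j$-degree, such that for large $j$ the map
\[
H^{2r}_{E_j}(f^{-1}O)\longrightarrow H^{2r}(X_b)
\]
has rank at least $\dim L_b$. Then some degeneration in the deformation class of $X$ has a limit motive of Tate type.
\end{theorem}
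\begin{proof}
Triangulate $B$ compatibly with the stratification, so that each chosen point $b$ is a vertex whose star lies in $O$. Let $x_v$ be the barycentric coordinates. For a simplex $I$, put
\[
X_I^c=f^{-1}\{x_v>c\text{ for all }v\in I\}.
\]
For small $c\geq0$, the diagram $I\mapsto R\Gamma(X_I^c)$ does not depend on $c$. It corresponds to $Rf_*\QQ$ under the equivalence between diagrams on the face poset and complexes constructible for the triangulation.

Fix a small $c>0$ and apply Proposition~\ref{prop:arc} with $\delta$ much smaller than $c$. Let $T_v$ be the union of the components of $\cW_0$ having a neighborhood that maps into $\{x_v>0\}$. Define $T_v'$ in the same way using $\{x_v>c\}$. Put $T_I=\bigcap_{v\in I}T_v$ and $T'_I=\bigcap_{v\in I}T'_v$. All limit points in $\cW_0$ of $X_I^c\times\gamma$ lie in $T_I$, and those of $X_I^{2c}\times\gamma$ lie in $T_I'$. The complex $R\Gamma(T,\Psi)$ is the colimit of the cohomology of the parts over $\gamma$ of neighborhoods of $T$. Restriction therefore gives maps of diagrams
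\begin{equation}\label{eq:sandwich}
R\Gamma(X_I^0)\to R\Gamma(T_I,\Psi)\to R\Gamma(X_I^c)\to R\Gamma(T_I',\Psi)\to R\Gamma(X_I^{2c}).
\end{equation}
The $T_v$ cover $\cW_0$, so the first two maps are isomorphisms on homotopy limits.

Extend coefficients to $\CC$ and let $g\in\bG(\CC)$. The first diagram is a retract of the second, on which $g$ acts. We obtain an endomorphism $\tilde g$ of $Rf_*\CC$. On global cohomology it is the action of $g$ on the limit motive. By \eqref{eq:sandwich}, the surjection $H^*(T_I,\Psi)\to H^*(X_I^c)$ has the same kernel as the motivic map to $H^*(T_I',\Psi)$. So every stalk $H^*(X_b)$ is an algebra in Nori motives, on which $\tilde g$ acts as $g$.

We claim that $\tilde g$ acts on $\cP_i$ by $\chi(g)^i$. The sheaf $\cP_{2n}$ is the intersection complex of $B$, and its top cohomology is $H^{4n}=\QQ(-2n)$. Hence $\det H^1(X_b)=\QQ(-2n)$ for a smooth fiber. By \eqref{eq:H1}, the motive $H^1(X_b)$ must then be a sum of copies of $\QQ(-1)$. By Lemma~\ref{lem:free}(1), $\tilde g$ acts by $\chi(g)$ on $H^1$ of every fiber. This proves the claim for the summands with full support.

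Now let $Z$ be a support, and assume the claim for all larger supports. A class in $H^{2r}_{E_j}(f^{-1}O)$ maps in $H^{2r}(T_b,\Psi)$ to the Gysin image of a degree-zero class on a resolution of the corresponding subvariety of $\cW$. So $\bG$ acts on it by $\chi^r$. By induction and \S\ref{ss:supports}, the characters occurring in $H^{2r}(X_b)/L_b$ are $\chi^i$ with $i>r$. These classes therefore lie in $L_b$, and by hypothesis they span it. By Lemma~\ref{lem:free}(2), $\bG$ acts on $N_b^m$ by $\chi^{m-r}$. This is the claim for the summands with support $Z$.

The perverse filtration on the limit motive is thus $\bG$-stable, and $\bG$ acts on its graded pieces by powers of $\chi$.
\end{proof}

\section{A two-parameter degeneration}\label{s:family}

Fix a deformation class satisfying \eqref{eq:plane}.

\subsection{A degenerating fibration of minimal length}\label{ss:minimal}
On a member whose Picard group is generated by an isotropic class, this class is nef up to sign. The facts in \S\ref{ss:supports} then give a fibration on a nearby projective member. Among all fibrations in the deformation class, choose one of \emph{minimal length}. Let $\lambda$ be its class and $\kappa_0$ an ample class.

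Place it in an algebraic family of fibrations that is locally complete for the classes $\lambda,\kappa_0$. By Lemma~\ref{lem:special}, the general member also has minimal length. By \eqref{eq:plane} and Witt's theorem, $\langle\lambda,\kappa_0\rangle^\perp$ contains a rational isotropic vector $\nu$. Consider the curves
\[
\tau\longmapsto e+\tau v-\tfrac12(v,v)\tau^2\nu
\]
in its period domain. Here $e,v$ are rational, $(e,e)=0$, $(e,\nu)=1$, and $v\in\langle e,\nu\rangle^\perp$ is positive. These curves cover modular curves, and their union is dense. We thus obtain a family of fibrations of minimal length over a punctured algebraic curve, with periods of this form and with $\operatorname{Im}\tau\to\infty$ at the puncture.

Let $q$ be a coordinate at the puncture. We shrink the curve and make finite base changes freely. In particular, we assume that the monodromy is unipotent, and that the supports and the N\'eron--Severi space $\langle e,\nu,v\rangle^\perp$ of the geometric generic fiber are defined over the curve. The weight-zero part of the limit of $H^2$ is $\QQ\nu$. A divisor is \emph{vertical} if it is supported on $q=0$.

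\subsection{A minimal model}
For a vertical Cartier divisor $V$, let $\|1_V\|$ be the norm of its canonical section in some smooth metric.

\begin{prop}\label{prop:model}
The family extends to a morphism $f\colon\cX\to\cB$ of normal projective models, with $\cX$ $\QQ$-factorial, $\cX_0$ reduced, $(\cX,\cX_0)$ dlt and $K_\cX\sim0$, such that the following holds. There are vertical Cartier divisors $V_1,\dots,V_m$ on $\cB$ such that, for
\[
F=\bigl(\log\|1_{V_a}\|/\log|q|\bigr)_a,
\]
every point of $\RR^m$ has a neighborhood $Q$ with $\lambda=0$ in the cohomology of $\{F\in Q,\ 0<q<\epsilon\}\subset\cB$ for small $\epsilon$.
\end{prop}
\begin{proof}
Let $X^{\an}\to B^{\an}$ be the Berkovich generic fiber, and let $\Delta\subset X^{\an}$ be the essential skeleton. On a toroidalization of $f$ \cite{ADK13}, the points of $\Delta$ are toroidal valuations. So the image of $\Delta$ lies in the cone complex of a model of $B$. Hence there are rational functions $u_a=s_a/s_0$ on $B$ whose valuations define a finite-to-one map on this image. Here the $s_a$ are sections of a very ample bundle. Adding general sections times a high power of $q$ does not change these valuations. We may thus assume that the divisors $D_a=f^*\divi(s_a)$ have simple normal crossings on the generic fiber.

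Take a semistable model of the pair $(X,\sum D_a)$ and run a $K$-minimal model program. It ends with $K\sim0$ \cite{Fuj11}. Next run a $D_0$-program over the curve. By \cite{HX13} it ends with $D_0$ semiample, which gives a model $\cB^{(0)}$ of $B$. Run a $D_1$-program over $\cB^{(0)}$ to get $\cB^{(1)}\to\cB^{(0)}$, and so on. All steps are isomorphisms on the generic fiber. Let $\cX\to\cB$ be the result.

For $1\gg\epsilon_0\gg\epsilon_1\gg\cdots$, every step is negative for $K+\cX_0+\sum\epsilon_aD_a$. This pair therefore stays dlt, and no $D_a$ contains a log canonical center of $(\cX,\cX_0)$. Each $D_a$ is a pullback from $\cB$. Put $V_a=\divi(u_a)-D_a+D_0$, and pass to a Cartier multiple.

The skeleton $\Delta$ is the dual complex of $\cX_0$, and the retraction $X^{\an}\to\Delta$ is a homotopy equivalence \cite{NX16}. The valuations of the $V_a$ factor through this retraction. They define a piecewise linear map $F_0\colon\Delta\to\RR^m$. Since the $D_a$ contain no log canonical center, $F_0$ is a multiple of the valuation of $(u_a)$. Hence each connected component of a fiber of $F_0$ lies in one fiber $X_b^{\an}$, where $b\in B^{\an}$ is a valuation of the function field.

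The class $\nu$ has weight zero, so it comes from $H^2(\Delta)=H^2(|X^{\an}|)$. It vanishes in the \'etale cohomology of the abelian variety $X_{\bar b}$, because $(\nu,\lambda)=0$. The group $H^2(|X_b^{\an}|)$ injects into that cohomology, by Raynaud's uniformization; see also \cite{Ber00}. Thus $\nu$ vanishes on every fiber of $F_0$, and hence on $F_0^{-1}(Q)$ for small $Q$.

On a complex fiber, $\nu$ is pulled back from $\Delta$ by the logarithm map of a resolution of $\cX$. The composite of that map with $F_0$ differs from $F$ by $o(1)$ as $q\to0$. After shrinking $Q$, the class $\nu$ therefore vanishes on $f^{-1}\{F\in Q,\ 0<q<\epsilon\}$.

Since $f$ is equidimensional over a normal base, there is a trace map $Rf_*\QQ[2n]\to\QQ$ over the ray. The class $f_*(\nu e\kappa_0^{n-1})$ vanishes on $\{F\in Q,\ 0<q<\epsilon\}$. It is a nonzero multiple of $\lambda$, because $b_2(B)=1$ and $\int\nu e\kappa_0^{n-1}\lambda^{n-1}\neq0$ by the Fujiki relation.
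\end{proof}

\subsection{Tubes}\label{ss:tubes}
Let $Q=\prod_a(\alpha_a/s,\beta_a/s)$ be a rational open box. Let $\mathfrak a$ be the fractional ideal on $\cB$ that is the sum of the ideals of the divisors $sV_a-\alpha_a\divi(q)$ and $\beta_a\divi(q)-sV_a$. Blow up $\mathfrak a$ and $\mathfrak a+\cO$. The difference of their divisors is an effective vertical Cartier divisor $V$, and
\[
G\coloneqq-\log\|1_V\|=s\,\bigl|\log|q|\bigr|\cdot\operatorname{dist}(F,\RR^m\smallsetminus Q)+O(1).
\]
The \emph{tubes} $\{G>R,\ q\neq0\}$ form a fundamental system of neighborhoods of the support $|V|$, with $q=0$ removed. They are semialgebraic, so the inclusions between them are homotopy equivalences for large $R$.

\begin{prop}\label{prop:tube}
For each support $Z$ there is a box $Q$ with the following property. For large $R$, the tube has a finite covering in which some connected component $\Omega$ of the preimage of $Z$ lies over $Z^\circ$, and the local branches of $f^{-1}(Z)$ have trivial monodromy on $\Omega$. Moreover, $\sup_{\Omega_q}G\to\infty$ as $q\to0$.
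\end{prop}
\begin{proof}
Take a resolution $\mathcal Z$ of the closure of $Z$ in $\cB$, on which the special fiber and the complement of $Z^\circ$ form a simple normal crossing divisor. Push the constant sheaves of $\cB$ and $\mathcal Z$, restricted to a positive ray, forward by $(F,q)$ to $\RR^m\times[0,\epsilon)$. Restrict to $\RR^m\times\{0\}$. The resulting complexes $\mathcal G_B$ and $\mathcal G_Z$ compute the cohomology of the nearby fibers, and their spectral sequences are multiplicative. The complex $\mathcal G_Z$ is supported on the piecewise linear image of the dual complex of $\mathcal Z_0$, which has dimension at most $k$.

By Proposition~\ref{prop:model}, $\lambda$ lies in the first step of the Leray filtration, with leading term in $H^1(\cH^1\mathcal G_B)$. The class $\lambda^k$ is nonzero on the fibers of $\mathcal Z$, and the $(k+1)$-st step of the filtration vanishes there. Hence the image of $(\cH^1\mathcal G_B)^{\otimes k}\to\cH^k\mathcal G_Z$ has nonzero $H^k$. It therefore has a nonzero stalk at some point $y$ outside the image of the $(k-1)$-skeleton.

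Take a small box $Q$ around $y$. Each component of the preimage of the tube in $\mathcal Z$ lies near a zero-dimensional stratum of $\mathcal Z_0$. Up to bounded error, it is defined there by a convex condition on the logarithms of the coordinates. So it lies over $Z^\circ$, it has the homotopy type of $(S^1)^{k+1}$, and $G$ grows on it as asserted. By the choice of $y$, for one of these components the part over the ray is a $k$-torus whose first homology injects into that of the part of the tube over the ray.

Let $\pi$ be the fundamental group of the corresponding component of the tube, and let $\pi'$ be the kernel of the winding number of $q$. The Milnor--L\^e fibration shows that $\pi'$ is finitely generated. So $\pi/[\pi',\pi']$ is polycyclic, and the group $\ZZ^{k+1}$ of our component injects into it. The monodromy on branches is finite. By Mal'cev's theorem, subgroups of polycyclic groups are closed in the profinite topology. Some finite covering therefore kills this monodromy.
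\end{proof}

Fix these data for every support. Replace $\cB$ by the normalized blowup of all the ideals used. Let $\cY_1$ be the functorial log resolution of the corresponding blowup of $(\cX,\cX_0)$. It maps to $\cB$. We pull the divisors $V$ and functions $G$ back to $\cY_1$. We write $\cN_R\subset\cY_1$ for the tubes and $\widetilde\cN_R$ for their coverings, leaving $Z$ implicit.

\subsection{A Poisson deformation}
Rescale $v$ so that the monodromy is $\tau\mapsto\tau+1$. Let $\kappa$ be a relatively ample rational class on $\cX$. After adding a positive multiple of $\lambda$, we may assume that $(\kappa,\kappa)/(v,v)$ is a square. Then there is a rational vector $v'\in\langle\kappa,\lambda\rangle$ with
\[
(v',\kappa)=0,\qquad(v',v')=-(v,v),\qquad(v',\lambda)>0.
\]
Put $\Lambda=\langle e,\nu,v,\kappa,\lambda\rangle^\perp$. This space is negative definite. The next construction is modeled on Kaledin's twistor deformations \cite{Kal06}.

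\begin{prop}\label{prop:deform}
There are a smooth algebraic surface $U$, with \'etale coordinates $(q,z)$ centered at a point $o$, and projective morphisms $\cY\to\fX\to U$, with the following properties.
\begin{enumerate}[(1)]
\item Over $z=0$ they restrict to $\cY_1\to\cX$. Over $q\neq0$ we have $\cY=\fX$, and this family is smooth.
\item The variety $\cY$ is smooth over the $z$-line, and $\{q=0\}$ is a relative simple normal crossing divisor. The family $\fX\to U$ is flat, with semi-log canonical fibers and trivial dualizing sheaf.
\item The class $\kappa$ extends to a relatively ample class on $\fX$, and the classes in $\Lambda$ extend. The class $\lambda$ does not extend to first order at $o$ along $q=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\sigma$ generate the canonical extension of $H^{2,0}$. Then $\sigma^n$ generates that of $H^{2n,0}$, so it trivializes $K_\cX$. Thus $\sigma$ is regular and nondegenerate at the generic points of $\cX_0$. By normality, its Poisson bracket extends to $\cX$, and $q$ is central. Hamiltonian vector fields preserve each component of $\cX_0$. They therefore preserve the ideals of \S\ref{ss:tubes} and lift to $\cY_1$.

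Let $\widehat\cO$ be the $q$-adic completion of the analytic structure sheaf of $\cX$. The fiber $\cX_0$ is Du Bois. Hence $H^1(\widehat\cO)=0$, and $H^2(\widehat\cO)\cong\CC[[q]]$ is generated by a \v Cech cocycle with constant values. Choose line bundles $\alpha$ on $\cX$ forming a basis of $\langle\kappa,\lambda\rangle\oplus\Lambda$, with transition functions $g_{ij}^\alpha$ on a fine Stein cover. Put
\[
H_{ij}=\sum_\alpha z_\alpha\log g^\alpha_{ij}.
\]
Work in the pro-unipotent group attached to the Poisson Lie algebra $(z_\alpha)\widehat\cO[[z_\alpha]]$. To first order, the products $\exp H_{ij}\exp H_{jk}\exp H_{ki}$ are locally constant with values in $\CC[[q,z_\alpha]]$, hence central. Suppose that this holds to a given order. The next term is then a $2$-cocycle of $\widehat\cO$, so it is cohomologous to a locally constant one. We correct the $H_{ij}$ by the corresponding $1$-cochain and continue.

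In the limit, the Hamiltonian automorphisms $\exp\{H_{ij},-\}$ satisfy the cocycle condition. They define a locally trivial formal deformation of $\cY_1\to\cX$. Its Kodaira--Spencer class in the direction $z_\alpha$ corresponds to $c_1(\alpha)$ under $\sigma$.

A line bundle $\beta$ extends over a locus defined by one equation, which vanishes when all $z_\alpha$ do. The functional $(\sigma,-)$ trivializes $H^2(\widehat\cO)$, so the linear part of this equation is a unit times $\sum z_\alpha(\alpha,\beta)$. Requiring that $\kappa$ and $\Lambda$ extend therefore cuts out a smooth formal surface with normal direction $v'$ to the original curve. Since $(v',\lambda)\neq0$, property (3) holds on it.

The deformation over this surface is projective, so it algebraizes over $\CC[[q,z]]$. All the data, including the identification over $z=0$, are of finite presentation. Artin approximation modulo $(q,z)^2$ gives the proposition.
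\end{proof}

\subsection{The multiplicative coordinate}\label{ss:w}
The period of this family has the form
\begin{equation}\label{eq:period}
\sigma=e+\tau v+\tau'v'-\tfrac12(v,v)(\tau^2-\tau'^2)\nu .
\end{equation}
The space $\langle e,\nu,v,v'\rangle$ is a sum of two hyperbolic planes. A finite index subgroup of the monodromy therefore acts on $\tau_\pm=\tau\pm\tau'$ through $\mathrm{SL}_2(\ZZ)^2$. By Borel's theorem, the modular invariants $j(\tau_\pm)$ are algebraic functions on $U$. By the nilpotent orbit theorem, $e^{2\pi i\tau_\pm}$ is $q$ times a holomorphic unit near $o$. Replacing $U$ by an affine \'etale neighborhood of $o$, we may assume that $1/j(\tau_\pm)$ is $q$ times a regular unit. Put
\[
w=e^{2\pi i\tau_+}/e^{2\pi i\tau_-}=e^{4\pi i\tau'},\qquad U_0=\{q=0\}.
\]
This function has three properties.
\begin{itemize}
\item It equals $1$ on $z=0$, and $(q,w)$ are analytic coordinates at $o$. This follows from Proposition~\ref{prop:deform}(3), since the obstruction to extending $\lambda$ is $(\nabla_z\sigma,\lambda)$.
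\item If $U$ and the two units are defined over a ring $A$, then $w$ is a unit in the $q$-adic completion of $\cO(U_A)$. Indeed, $e^{2\pi i\tau}\in j^{-1}(1+j^{-1}\ZZ[[j^{-1}]])$. In particular, $w|_{U_0}$ is a regular function.
\item For a root of unity $\zeta$, the branches of $w=\zeta$ are algebraic, because they lie on modular correspondences.
\end{itemize}

Lift $\partial/\partial w$ locally to holomorphic logarithmic vector fields on $\cY$, and patch them with a partition of unity. The flow along $|w|=1$ identifies the nearby slices $w=\text{const}$ with $\cY_1$ as $C^\infty$ manifolds, over a fixed $q$-disc. It preserves $q$. It multiplies local equations of the vertical components by functions that are $1+O(w-1)$ in the $C^1$-norm. We use this identification from now on.

\section{Torsion branches and algebraic cycles}\label{s:torsion}

\subsection{The cohomology of the tubes}\label{ss:setup}
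Fix a support $Z$. The components of $V$ extend to $\cY$. Take roots of sufficiently divisible order of all vertical components. By Abhyankar's lemma, the covering $\widetilde\cN_R$ extends to a finite \'etale covering of a neighborhood of $|V|$ in this root stack. Its restriction to $|V|$ is algebraic. After replacing $U$ by an \'etale neighborhood of $o$, it extends to a covering $\mathcal T$ of $|V|$, proper over $U_0$.

Fix a prime $\ell$ not dividing the orders of the roots, and let $\jmath$ be the inclusion of $\{q\neq0\}$. By Proposition~\ref{prop:deform}(2), the groups
\[
\HH_x=H^{2r}\bigl(\mathcal T_x,R\jmath_*\ZZ_\ell(r)\bigr),\qquad x\in U_0,
\]
form a lisse sheaf on $U_0$. They can be computed on any curve transversal to $U_0$ at $x$. In particular, $\HH_o=H^{2r}(\widetilde\cN_R,\ZZ_\ell(r))$ for large $R$.

Apply \S\ref{ss:cycles} to $\widetilde\cN_R$, to the class $\kappa$, and to the union of the supports of dimension at most $k$ in the fibers. We get an operator $\Gamma_1$ on $\HH_o\otimes\QQ$. By Proposition~\ref{prop:tube}, the branches of $f^{-1}(Z)$ over $\Omega$ are closed analytic subsets of $\widetilde\cN_R$. Their classes span $L_b$ at each $b\in\Omega$. We can therefore choose classes
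\[
\xi_1,\dots,\xi_{\dim L_b}\in\HH_o
\]
that lie rationally in the image of $\Gamma_1$ and restrict to a basis of $L_b$. Choose $M$ so that any classes congruent to the $\xi_i$ modulo $\ell^M$ have linearly independent restrictions to $X_b$. One $M$ works for all $b\in\Omega$, since $\Omega$ is connected, and for all the finitely many supports.

The local monodromy invariants in $H^2$ form the space $\langle\nu,\kappa,\lambda\rangle\oplus\Lambda$. Modulo $\Lambda$ and the radical $\QQ\nu$, they give a local system of hyperbolic planes on $U_0$. Replace $U$ by an \'etale neighborhood once more, keeping $U_0$ connected, so that
\begin{equation}\label{eq:constant}
\text{all the sheaves }\HH/\ell^M\text{ are constant, and the two isotropic lines are not interchanged.}
\end{equation}

Write $w|_{U_0}=u^N$, with $N$ maximal and $u(o)=1$. For a large prime $p$, let $o_p\in U_0$ be the point near $o$ where $u=e^{2\pi i/p}$. Let $C_p$ be the branch $w=e^{2\pi iN/p}$ through it. On $C_p$ we have $\tau'=N/2p$. Put $c=N(v',\lambda)/2$. By \eqref{eq:period}, the isotropic class
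\[
\mu_p=p\lambda-c\nu
\]
is of type $(1,1)$ along $C_p$. From now on, constants do not depend on $p$.

\subsection{Fibrations and polarizations on the torsion branches}
The wall estimate below is similar to the one in \cite[\S5]{EM26}.

\begin{lemma}\label{lem:walls}
There is $\epsilon>0$ such that, for large $p$, the class $\mu_p$ is nef on all fibers over $C_p$ with $0<|q|<\epsilon$. For each large $y$, the fibration with $\tau=iy$ and $\tau'=0$ has an approximating sequence $(X_p,h_p)$ such that $t_p=p$, the variety $X_p$ is a fiber over $C_p$, and $(h_p,\mu_p)$ is constant.
\end{lemma}
\begin{proof}
Fix a large integer $a$, and put $h=s\lambda-e-a\nu$. Then $(h,h)=2a$, $(h,\lambda)=0$ and $(h,\mu_p)=c$. At the point $\tau=iy_p$ of $C_p$, this class is of type $(1,1)$ exactly when
\[
s=\frac pc\Bigl(a+\tfrac12(v,v)(y_p^2+\tau'^2)\Bigr).
\]
Choose $y_p=y+O(1/p)$ so that $s$ is an integer. This defines $X_p$. Let $h_p$ be a fixed integral multiple of $h$. It remains to show that $\mu_p$ is nef and $h$ is ample.

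By \cite{AV20}, the walls of the K\"ahler cone are orthogonal to integral $(1,1)$-classes $\delta$ with $-D\leq(\delta,\delta)<0$, where $D$ depends only on the deformation class. Since $\kappa$ is ample, it suffices to show that no such $\delta$ is orthogonal to a class
\[
\omega=x_1\kappa+x_2\mu_p+x_3h,\qquad x_i\geq0,\quad x_1+x_3>0.
\]
On fibers other than $X_p$ we take $x_3=0$.

Suppose that $(\delta,\omega)=0$. The projection of $\nu$ to the positive space $\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma,\omega\rangle$ has square at most
\[
\frac1{(v,v)(\operatorname{Im}\tau)^2}+\frac1{2a}.
\]
Its projection to the negative definite complement has the opposite square, and $\delta$ lies in that complement. For $a$ and $\operatorname{Im}\tau$ large, the Cauchy--Schwarz inequality and integrality give $(\delta,\nu)=0$. The imaginary part of $(\delta,\sigma)=0$ then gives $(\delta,v)=0$. Hence
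\[
\delta=\alpha\kappa+\beta\mu_p+\delta',\qquad\delta'\in\Lambda,
\]
where $\alpha$ and $\beta$ have bounded denominators.

For large $p$, the projection of $\omega$ to $\langle\kappa,\mu_p\rangle$ is $x\kappa+x'\mu_p$ with $x>0$ and $x'\geq0$. If $\alpha=0$, then $\beta=0$ and $(\delta,\kappa)=0$, which is impossible for a wall. So we may assume that $\alpha>0$. Then $(\delta,\mu_p)>0$, so $(\delta,\kappa)\leq0$ and $\beta<0$. It follows that $(\delta,\delta)\leq\alpha\beta p(\kappa,\lambda)<-D$ for large $p$, a contradiction.
\end{proof}

Thus $\mu_p$ defines a family of fibrations $f_p$ over the punctured disc in $C_p$. The triples $(X_p,h_p,\mu_p)$ form a bounded family. On any irreducible parameter variety in which they are dense, the isotropic class is generically nef, hence semiample. By noetherian induction, the fibrations $f_p$ on the $X_p$ and their supports also form a bounded family. We record three consequences.
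\begin{enumerate}[(B1)]
\item Let $E_p$ be the preimage under $f_p$ of the closure of the union of the supports of dimension at most $k$ of the generic fiber over $C_p$. By Lemma~\ref{lem:special}, $E_p\cap X_p$ has codimension at least $r$ and bounded $h_p$-degree.
\item By the same lemma and its proof, the local systems in the decomposition theorem for the generic fiber over $C_p$ have bounded rank.
\item For every $q$, a smooth fiber of $f_p$ is polarized by $h_p$ with bounded degree. On it $\lambda$ vanishes, and $\kappa$ is $O(p)$ times $h_p$.
\end{enumerate}

\subsection{The tubes are almost saturated}

\begin{lemma}\label{lem:drift}
There is a constant $C_0$ such that, for large $p$ and $0<|q|<\epsilon$, the oscillation of $G$ on each fiber of $f_p$ is at most $C_0$.
\end{lemma}
\begin{proof}
By equidimensionality, it is enough to treat smooth fibers. Use a K\"ahler metric on $\cY$ whose class on smooth fibers is a multiple of $\kappa$. By (B3), any two points of a smooth fiber lie on a smooth curve $\Sigma$ of area $O(p)$ and of $\lambda$-degree zero. Apply \eqref{eq:energy} to the map $\phi\colon\cY_1\to\cB$, with $t=p$. It gives $\int\rho^2\leq C/p$, and hence $\int\rho\leq C$. The constants are uniform in $q$, because $\phi$ is a morphism across $q=0$.

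Let $\theta$ be the form $d^cG$ for the complex structure of $\cY_1$. Since $V$ comes from $\cB$, we have $|d\theta|\leq C\rho^2$ on $\Sigma$. By the last paragraph of \S\ref{ss:w}, the function $G$ has the form required in Lemma~\ref{lem:osc}, and $\theta$ differs by $O(1/p)$ from $d^cG$ for the structure of $\Sigma$. Put $\mathcal E=\int_\Sigma|dG|^2$. Stokes' theorem and the Cauchy--Schwarz inequality give
\[
\mathcal E\leq C\osc G\int|d\theta|+\frac Cp\int|dG|\leq\frac{C\osc G}p+C\sqrt{\mathcal E/p}.
\]
Hence $\mathcal E\leq C(1+\osc G)/p$ and $\int|dG|\leq C\sqrt{1+\osc G}$. Lemma~\ref{lem:osc} now gives
\[
\osc G\leq C\sqrt{1+\osc G}+C(1+\osc G)/p.
\]
For large $p$, this bounds $\osc G$.
\end{proof}

\subsection{Reduction modulo $p$}
We need two results from the literature.
\begin{itemize}
\item (Dvornicich--Zannier \cite{DZ07}; see also \cite{Zan10}.) Let $u$ be a rational function on a geometrically integral curve over a number field $K_0$. Suppose that $u$ is not geometrically a proper power. Then $u^{-1}(\zeta)$ is irreducible over $K_0(\zeta)$ for all but finitely many roots of unity $\zeta$.
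\item (Witaszek \cite[Theorem~1.2]{Wit}.) A line bundle on a proper scheme over an excellent base is relatively semiample if it is so in characteristic zero and on every fiber of positive characteristic.
\end{itemize}
The first statement extends to finitely generated $K_0$. Indeed, its hypothesis amounts to the absolute irreducibility of finitely many pullbacks of the curve. It therefore survives a general specialization to a number field, and so does a factorization of a fiber.

\begin{prop}\label{prop:modp}
For large $p$, the fibration $f_p$ extends to a morphism on $\cY|_{C_p}$ across $q=0$, and $|V|$ is a union of its fibers. Let $\Gamma_p$ be the operator on $\HH_{o_p}\otimes\QQ$ that \S\ref{ss:cycles} attaches to $f_p$, $\kappa$ and $E_p$. There is an isomorphism $\gamma_p\colon\HH_o\to\HH_{o_p}$, equal to the identity modulo $\ell^M$, such that $\gamma_p\Gamma_1=\Gamma_p\gamma_p$.
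\end{prop}
\begin{proof}
\emph{Step 1: a $p$-adic conjugate of $C_p$.} Spread out all the fixed data over a smooth finitely generated $\ZZ$-algebra $A\subset\CC$, with fraction field $K_0$. After localizing $A$, we may assume the following.
\begin{itemize}
\item The vertical divisor has relative simple normal crossings, and its components are geometrically irreducible in all fibers.
\item The sheaves $\HH$ are lisse, and \eqref{eq:constant} holds over $A$.
\item On the branch $w=1$, the coverings are \'etale locally pulled back from $\cB$.
\item On that branch, the length of the geometric generic fibration is the same in all characteristics. This follows from generic base change and the tameness of the finitely many local systems involved.
\end{itemize}

For large $p$, let $\cO$ be the completed strict henselization of $A[\zeta_p]$ at a height-one prime over $p$. The function $u$ is \'etale at $o$. By Hensel's lemma, there is a point $o'\in U_0(\cO)$ with the same reduction as $o$ and with $u(o')=\zeta_p$. By Dvornicich--Zannier, the points of $U_0$ where $u$ is a primitive $p$-th root of unity form one Galois orbit over $K_0$. So $o'$ is conjugate to $o_p$.

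Put $S=\Spec\cO[[q]]$. By \S\ref{ss:w}, the formal branches $w=1$ through $o$ and $w=\zeta_p^N$ through $o'$ are two maps $S\to U$. They agree modulo the maximal ideal of $\cO$. The second is conjugate to the formal branch of $C_p$, so it suffices to prove the assertions for it. We define $\gamma_p$ by specialization to the common closed point, followed by the Galois conjugation. It is the identity modulo $\ell^M$ by \eqref{eq:constant}.

\emph{Step 2: the two fibrations agree modulo $p$.} Let $\cY_S$ be the family over the second branch. It is regular, and its reduction is that of $\cY_1$. Extend a multiple of the conjugate of $\mu_p$ to a line bundle $\mu$ on it.

Consider the generic fiber in characteristic $p$. By \eqref{eq:constant}, the classes $\mu$ and $\lambda$ span the same isotropic line modulo $\nu$. So $\mu-c'\lambda\in\QQ_\ell\nu$, where $c'=(\mu,\kappa)/(\lambda,\kappa)$ is positive and rational. This divisor class is isotropic and orthogonal to $\kappa$. By the Hodge index theorem it is numerically trivial, and hence torsion since $b_1=0$.

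The vertical components lift to $\cY_S$. Passing to a multiple and adding a vertical divisor, we may therefore assume that the whole reduction of $\mu$ is the pullback of an ample bundle on the reduction of $\cB$. In particular, $\mu$ is nef on the closed fiber, and so on every fiber over $S$.

The bundle $\mu$ is relatively semiample in characteristic zero. At points with $q\neq0$, this follows from \S\ref{ss:supports}. At $q=0$, we argue as follows. The ample bundle on $\cB$ can be chosen as a large multiple of an ample bundle from the base in Proposition~\ref{prop:model}, twisted by the ideals of \S\ref{ss:tubes}. These ideals deform with $\cY\to\fX$: they are sums of ideals of vertical Cartier divisors, which we include in the data of Proposition~\ref{prop:deform}. Accordingly, $\mu$ is a quotient of a sum of line bundles $\mu_0(-D)$. Here $\mu_0$ is the extension whose reduction is that large multiple, and $D$ runs over finitely many vertical Cartier divisors on $\fX$ whose reductions come from the same base. For a large enough multiple, each $\mu_0(-D)$ is nef on the closed fiber and numerically trivial over $\fX$, hence so on all fibers.

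Over the algebraic curve carrying the branch, $\fX$ is klt with trivial canonical class, by inversion of adjunction. Its singularities are rational, so a multiple of $\mu_0(-D)$ descends to it. This bundle is semiample on the generic fiber, so it has a good minimal model over the curve \cite{HX13}. The program does not change the fibers on which the bundle is nef. Thus each $\mu_0(-D)$ is semiample near $q=0$. At every point one of them generates $\mu$, so $\mu$ is semiample there too.

By Witaszek's theorem, $\mu$ defines a morphism $f_S\colon\cY_S\to\cB_S$ with connected fibers. Its reduction is the reduction of $f$, followed by a universal homeomorphism. The divisor $V$ is numerically trivial on the closed fibers of $f_S$, hence on all of them. It is effective, so $|V|$ is a union of fibers.

\emph{Step 3: the supports agree modulo $p$.} Apply Lemma~\ref{lem:special} to $f_S$ over the local ring of $S$ at the generic point of its reduction. This is allowed for large $p$, by (B2). The fibration in characteristic $p$ has the same length as $f$. This length is minimal in the deformation class, by \S\ref{ss:minimal}. So the two lengths are equal. Each simple summand for $f_S$ therefore specializes to a simple summand for $f$, with support of the same dimension. Nearby cycles respect $\kappa$, and hence the canonical splitting. They thus carry the projection onto the supports of dimension at most $k$ to the corresponding projection in characteristic $p$.

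\emph{Step 4: the operators agree.} Let $\alpha$ be a class in the stalk of $\HH\otimes\QQ$ at the closed point of $S$. Take the strict henselization of $\cB_S$ at a point of $f_S(|V|)$. By proper base change, the covering $\mathcal T$ extends over it, and $\alpha$ defines a class on the part $q\neq0$ of the extended covering. Form the cycle $\varpi(\alpha)$ on the generic fiber and take its closure in $q\neq0$.

Since $\varpi$ is local on the base, these cycles glue to a section of $\jmath_*\cH^{2r}_{E}\QQ_\ell(r)$ on $\mathcal T$, where $E$ is the closure of the conjugate of $E_p$. By purity, this section has a class in $\HH\otimes\QQ$. Restricted to characteristic zero, the class is $\Gamma_p\alpha$.

We compute the reduction of the cycle at the generic points of the supports in characteristic $p$. The covering is trivial on the fiber over such a point, hence over an \'etale neighborhood of it. By Step~3, the reduction is the cycle $\varpi(\alpha)$ formed with the reduction of $f$. The same argument applies to the branch $w=1$, and gives the same cycle in characteristic $p$. Hence $\gamma_p\Gamma_1=\Gamma_p\gamma_p$.
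\end{proof}

\subsection{Proof of Theorem~\ref{A}}
Choose $R_0$ so large that $\cN_{R_0}$ lies over $|q|<\epsilon$, and that the inclusions $\widetilde\cN_R\subset\widetilde\cN_{R_0}$ are homotopy equivalences. Put $R_1=R_0+C_0$. The trivialization of \S\ref{ss:w} identifies both $\HH_o$ and $\HH_{o_p}$ with the cohomology of these tubes. By \eqref{eq:constant}, we then have $\gamma_p\xi_i\equiv\xi_i$ modulo $\ell^M$.

Write $\xi_i=\Gamma_1\alpha_i$. By Lemma~\ref{lem:drift}, the largest $f_p$-saturated open subset of $\cN_{R_0}$ contains $\cN_{R_1}$. So the cycle $\varpi(\gamma_p\alpha_i)$, formed with $f_p$, is defined on all of $\widetilde\cN_{R_1}$. It is supported over $E_p$. By Proposition~\ref{prop:modp}, its class is $\gamma_p\xi_i$ on a sufficiently small tube, and therefore on $\widetilde\cN_{R_1}$. The point is that $R_1$ does not depend on $p$.

Now choose $y$ so large that, for every support, $\Omega$ contains a point $b$ over $\tau=iy$ with $G(b)>R_1$. Let $f\colon X'\to B'$ be the fibration at this parameter, and let $(X_p,h_p)$ be the approximating sequence of Lemma~\ref{lem:walls}. Choose a small neighborhood $O\subset B'$ of the image of $b$. For large $p$, the subset $f^{-1}O$ of $X_p$ lifts to $\widetilde\cN_{R_1}$. The classes $\gamma_p\xi_i$ restrict to classes on it that are supported on $E_p\cap X_p$. By the choice of $M$, their restrictions to $X'_b$ are linearly independent.

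Together with (B1), this verifies the hypothesis of Theorem~\ref{thm:criterion}. Hence the deformation class contains a degeneration with limit motive of Tate type. By Proposition~\ref{prop:limit}, it contains a projective member with abelian motive. By \cite[Theorem~1.1]{Sol22}, if one projective member of a deformation class with $b_2\geq4$ has an abelian motive, then all of them do. \qed

\section{Applications}\label{s:appl}

\subsection{The motivic Mumford--Tate conjecture}
\begin{proof}[Proof of Theorem~\ref{B}]
Hodge classes on abelian motives are motivated \cite[Th\'eor\`eme~0.6.2]{And96b}. So Theorem~\ref{A} gives $\MT(X_\CC)=\bG_{\mot}(X_\CC)$. The equality with $\bG_\ell(X)^\circ$ is \cite[Theorem~A]{IZ26}. It also follows directly: we now have $\bG_\ell(X)^\circ\subseteq\MT(X_\CC)_{\QQ_\ell}$, the projection of the latter group to degree two has finite kernel \cite{TZ26}, and the two groups have the same image there \cite{And96a}.
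\end{proof}

\begin{cor}\label{cor:AH}
Let $Y$ be a product of complex abelian varieties and projective hyper-K\"ahler varieties satisfying \eqref{eq:plane}. Then every Hodge class on $Y$ is motivated, and hence absolute Hodge. In particular, the Lefschetz standard conjecture for all smooth complex projective varieties implies the Hodge conjecture for $Y$.
\end{cor}
\begin{proof}
The motive of $Y$ is abelian by Theorem~\ref{A}. Motivated classes are absolute Hodge, and they are algebraic under the Lefschetz standard conjecture \cite{And96b}.
\end{proof}

\subsection{Periods}
\begin{cor}\label{cor:periods}
Let $X$ be a hyper-K\"ahler variety over $\overline\QQ$ that satisfies \eqref{eq:plane} and has Picard number $b_2-2$. Then the periods of its total cohomology generate a field of transcendence degree $2=\dim\bG_{\mot}(X_\CC)$.
\end{cor}
\begin{proof}
The transcendental lattice has rank two, so the Kuga--Satake variety is isogenous to a power of an elliptic curve $E$ with complex multiplication. By \cite{KSV19} and Corollary~\ref{cor:AH}, the motive of $X$ lies in the tensor category generated by that of $E$. The induced map of motivic Galois groups is an isogeny of two-dimensional tori. Motivated cycles are defined over $\overline\QQ$, so the period field of $E$ is a finite extension of that of $X$. It has transcendence degree two by Chudnovsky's theorem \cite{Chu80}.
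\end{proof}

\end{document}
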